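\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}^{+}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Monotonicity and uniqueness in arbitrary epigraphs]{Monotonicity in arbitrary epigraphs for the nonlocal Bellman operator and the Laplacian, and the sharp dimensions for uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that bounded positive solutions of the Dirichlet problem for the Allen--Cahn equation, and for every equation of KPP type, are monotone in an arbitrary continuous epigraph of any dimension. The operator may be the uniformly elliptic nonlocal Bellman operator, a nonlocal Isaacs operator or the Laplacian. We then determine exactly when the solution is unique. For $(-\Delta)^su=u-u^p$ with $0<s\le1$, uniqueness holds in all open subsets of $\R^n$ if and only if $(n-2s)p\le n+2s$, and in all epigraphs if and only if $(n-1-2s)p\le n-1+2s$. Thus, for $-\Delta u=u-u^3$, the monotonicity theorem of Berestycki, Caffarelli and Nirenberg needs no Lipschitz condition on the graph, while their uniqueness theorem survives without it precisely when $n\le5$. It also follows that the uniqueness conjecture of Berestycki and Graham for strong-KPP reactions fails in every dimension $n\ge3$.
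\end{abstract}
\maketitle
{\small {\bf Keywords:} Uniformly elliptic nonlocal Bellman operator; Maximum principles; Sliding method; Epigraphs; Allen--Cahn and KPP equations; Monotonicity, uniqueness and non-uniqueness.}

\section{Introduction}

\subsection{Background and setting of the problem}
This paper deals with the Dirichlet problem
\begin{equation}\label{PDE}
-\I u=f(u),\quad u>0\quad\text{in }\Omega,\qquad\quad u=0\quad\text{in }\R^n\setminus\Omega,
\end{equation}
in an open set $\Omega\subset\R^n$. The main case is the epigraph
\[
E:=\{x=(x',x_n)\in\R^n\mid x_n>\varphi(x')\},\qquad n\ge2,
\]
of a function $\varphi:\R^{n-1}\to\R$ that is merely continuous. The operator $\I$ is either the Laplacian, in which case we put $s=1$, or a nonlocal operator of order $2s\in(0,2)$ of the form
\begin{equation}\label{Def}
\I u=\inf_a\sup_b L_{K_{ab}}u,\qquad L_Ku(x):=P.V.\int_{\R^n}\big(u(y)-u(x)\big)K(y-x)\,dy.
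\end{equation}
The kernels are even and satisfy, with fixed constants $0<c_*\le C_*$,
\begin{equation}\label{ell}
c_*|y|^{-n-2s}\le K(y)\le C_*|y|^{-n-2s}.
\end{equation}
This class contains the uniformly elliptic nonlocal Bellman operator
\[
\mathrm F_su(x):=\inf\left\{P.V.\int_{\R^n}\frac{u(y)-u(x)}{|A^{-1}(y-x)|^{n+2s}}\,dy\ \Big|\ 0<\theta I\le A\le\Theta I\right\}
\]
studied by Dai and Qin \cite{DQ}, and the uniformly elliptic nonlocal Monge--Amp\`ere operator $\mathrm D_s$ of Caffarelli and Charro \cite{CC}. For $\theta=\Theta$, the operator $-\mathrm F_s$ is a multiple of the fractional Laplacian $(-\Delta)^s$.

By a \emph{solution} of \eqref{PDE} we always mean a bounded continuous function on $\R^n$ which satisfies \eqref{PDE} pointwise and belongs to $C^{2s+\eps}_{loc}(\Omega)$ for some $\eps>0$ (to $C^2(\Omega)$ if $s=1$). The nonlinearity is of KPP type:
\begin{equation}\label{KPP}
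f\in C^{0,1}_{loc}([0,\infty)),\qquad f(0)=0,\qquad t\mapsto f(t)/t\ \text{ is nonincreasing on }(0,\infty).
\end{equation}

\smallskip

Monotonicity in coercive epigraphs goes back to Esteban and Lions \cite{EL}. Berestycki, Caffarelli and Nirenberg \cite{BCN1} treated globally Lipschitz epigraphs and a class of nonlinearities modelled on $u-u^3$. They proved that the bounded positive solution is unique and increases in $x_n$. For the Laplacian, further classes of graphs have since been handled. Beuvin, Farina and Sciunzi \cite{BFS} obtained monotonicity in a large class of epigraphs bounded from below, and Berestycki and Graham \cite{BG2} obtained uniqueness under asymptotic conditions on the graph. For $(-\Delta)^s$, the Lipschitz and coercive cases are due to Dipierro, Soave and Valdinoci \cite{DSV}. We also refer to \cite{CW}, to \cite{CGW} for recent results in half-spaces, and to the survey \cite{CGL}.

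Dai and Qin \cite[Section 4]{DQ} considered $\mathrm F_s$ in an arbitrary continuous epigraph. They proved monotonicity when $f$ is nonincreasing. For nonlinearities like $u-u^3$ they identified the limit of $u$ far from the boundary, but obtained monotonicity only in half-spaces and coercive epigraphs, and only for a modified operator in which $e_n$ is an eigenvector of every matrix $A$.

The usual methods meet a real obstacle in a general epigraph. It may contain arbitrarily deep wells, in which $u$ is small and $f$ is increasing. The moving plane then has no starting position. The sliding method has none either, because no fixed translation carries $E$ into the region where $u$ is close to $1$.

\smallskip

Uniqueness is the subject of a general conjecture. If $f(t)/t$ is strictly decreasing (the \emph{strong-KPP} case), the positive solution in a bounded domain is unique \cite{BO}. Berestycki and Graham \cite{BG1} extended this, for the Laplacian, to uniformly smooth unbounded domains, provided that $f'(0)$ stays away from the principal eigenvalues of the limit domains. They conjectured that this spectral condition is unnecessary.

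\subsection{Main results}
The contents of the paper are as follows.

\smallskip

Section 2 contains a \emph{maximum principle in arbitrary open sets} for the operators \eqref{Def}, and an energy estimate which allows us to integrate by parts near a rough boundary.

\smallskip

In Section 3 we prove \emph{monotonicity} (Theorems \ref{mono-nl} and \ref{mono-loc}):
\begin{itemize}
\item[(A)] \emph{Assume \eqref{KPP}. For the Laplacian and for every operator \eqref{Def}, every solution of \eqref{PDE} in every epigraph is strictly increasing in $x_n$.}
\end{itemize}
The proof neither moves a plane nor varies the length of a translation. It shows that a failure of monotonicity would force exponential behavior of $u$. The tails of the kernel exclude this when $s<1$, and a Hardy inequality excludes it when $s=1$.

\smallskip

Sections 4 and 5 are devoted to \emph{uniqueness} for the model problem
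\begin{equation}\label{model}
(-\Delta)^su=u-u^p,\quad u>0\quad\text{in }\Omega,\qquad\quad u=0\quad\text{in }\R^n\setminus\Omega,
\end{equation}
where $0<s\le1$ and $p>1$. Set
\[
N:=2s\,\frac{p+1}{p-1}.
\]
Theorems \ref{uniq-open}, \ref{uniq-epi}, \ref{non-open} and \ref{non-epi} give a complete answer:
\begin{itemize}
\item[(B)] \emph{Problem \eqref{model} has at most one solution in every open set $\Omega\subset\R^n$ if and only if $n\le N$.}
\item[(C)] \emph{Problem \eqref{model} has at most one solution in every epigraph $E\subset\R^n$ if and only if $n\le N+1$.}
\end{itemize}
So, although $u^p$ is an absorption term, the thresholds are the critical Sobolev exponents of $\R^n$ and $\R^{n-1}$. The counterexamples have smooth boundaries. For $s=1$, the one in (B) is $\R^n$ with an almost periodic array of balls removed. It is uniformly smooth, and it disproves the conjecture of Berestycki and Graham for each $n\ge3$ (Corollary \ref{BGcor}).

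\begin{rem}
Statements (B) and (C) are proved for $(-\Delta)^s$ only. For $\mathrm F_s$ with $\theta<\Theta$ we prove uniqueness when $\varphi$ is uniformly continuous (Corollary \ref{uc}). The hypotheses of \cite{BCN1,DQ} also allow nonlinearities that violate \eqref{KPP}, and we do not decide whether (A) holds for those.
\end{rem}

\subsection{A typical example: the Allen--Cahn equation}
For $f(u)=u-u^3$ we have $N=4s$. Positive solutions of $-\Delta u=u-u^3$ are therefore monotone in all epigraphs of all dimensions. They are unique in all epigraphs exactly when $n\le5$, and in all domains exactly when $n\le4$. For the half-Laplacian these two bounds are $3$ and $2$. For $s<\frac14$, uniqueness already fails in a smooth planar epigraph. For the Fisher equation $-\Delta u=u-u^2$ the bounds are $7$ and $6$.

\smallskip

Throughout, $c$ and $C$ are positive constants which may change at each occurrence, $B_R$ is the ball of radius $R$ centered at the origin, and
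\[
\omega(x):=(1+|x|)^{-n-2s}.
\]

\section{Maximum principles and energy estimates in arbitrary open sets}

\subsection{A maximum principle for nonlocal operators}
In this subsection $0<s<1$ and $\I$ is given by \eqref{Def}. Let $\M:=\sup_KL_K$, the supremum being taken over all even kernels satisfying \eqref{ell}. The operator $\I$ is translation invariant and positively homogeneous, and $\I u-\I v\le\M(u-v)$. For a solution $u$ we put $L:=\sup\{|f(t)|/t\mid0<t\le\sup u\}$.

We use the following estimate of Caffarelli and Silvestre \cite[Theorem 5.1]{CS2}. If $u\ge0$ is bounded and continuous, and $\M u\ge-A$ in $B_1$ in the viscosity sense with $A\ge0$, then
\begin{equation}\label{half}
u(0)\le C_0\big(\omega*u(0)+A\big),\qquad C_0=C_0(n,s,c_*,C_*).
\end{equation}

\begin{lem}\label{upper}
Assume \eqref{KPP} and let $u$ be a solution of \eqref{PDE}. Then $u\le C\,\omega*u$ in $\R^n$.
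\end{lem}
\begin{proof}
We have $\M u\ge-Lu$ in $\Omega$. Since $u$ attains its global minimum at every point outside $\Omega$, this inequality holds in $\R^n$ in the viscosity sense. Rescaling \eqref{half} gives, for $0<r\le1$,
\[
u(x)\le C_0r^{-n}\,\omega*u(x)+C_0Lr^{2s}\sup_{B_r(x)}u .
\]
Fix $r$ with $C_0Lr^{2s}\le2^{-n-2s-1}$, and note that $\omega*u(y)\le2^{n+2s}\omega*u(x)$ for $|x-y|\le1$. A global bound $u\le A\,\omega*u+B$ then improves to $u\le(C_0r^{-n}+A/2)\,\omega*u+B/2$. Starting from $A=0$, $B=\sup u$ and iterating, we get $u\le2C_0r^{-n}\omega*u$.
\end{proof}

\begin{thm}[Maximum principle in arbitrary open sets]\label{MP}
Assume \eqref{KPP} and let $u$ be a solution of \eqref{PDE}. Let $v\ge0$ be bounded and continuous in $\R^n$, positive and of class $C^{2s+\eps}_{loc}$ in $\Omega$, with $-\I v\ge f(v)$ in $\Omega$. Suppose that for each $\kappa\in[0,1)$ such that $v\ge\kappa u$ there is $\delta>0$ with
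\begin{equation}\label{MP-con}
\omega*(v-\kappa u)\ge\delta\,\omega*u\qquad\text{in }\Omega.
\end{equation}
Then $v\ge u$ in $\R^n$.
\end{thm}
\begin{proof}
Suppose that $\kappa:=\inf_\Omega v/u<1$. Put $z:=v-\kappa u\ge0$ and let $0<\alpha<1-\kappa$. Every point where $\alpha u>z$ belongs to $\Omega$ and satisfies $v<u$. At such a point, \eqref{KPP} gives
\begin{equation}\label{MP-1}
\M(\alpha u-z)\ge(\kappa+\alpha)\I u-\I v\ge f(v)-(\kappa+\alpha)f(u)\ge\frac{f(u)}{u}(z-\alpha u)\ge-L\alpha u.
\end{equation}
By the definition of $\kappa$, such a point exists. We take it as the origin; the constants below depend neither on this point nor on $\alpha$.

Set $m:=\omega*u(0)>0$. By Lemma \ref{upper}, $u\le C_1m$ in $\overline{B_2}$. Fix a smooth function $0\le b\le1$ with $b(0)=0$ and $b=1$ outside $B_1$, and let
\[
h:=\alpha u-z-\alpha C_1m\,b.
\]
Then $h(0)>0$, and $h\le0$ in $\overline{B_2}\setminus B_1$. So $h$ attains a positive maximum over $\overline{B_2}$ at some $\bar x\in B_1$. There \eqref{MP-1} applies and yields
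\begin{equation}\label{MP-2}
\M h(\bar x)\ge-C\alpha m.
\end{equation}

On the other hand, let $K$ be any admissible kernel. We have $K(y-\bar x)\ge c_*\omega(y)$ for all $y$, and $K(y-\bar x)\le C\omega(y)$ for $|y|\ge2$. The function $h-h(\bar x)$ is nonpositive in $B_2$ and is everywhere at most $\alpha u-z$. Hence
\[
L_Kh(\bar x)\le c_*\int_{B_2}(\alpha u-z)\,\omega\,dy+\int_{\R^n\setminus B_2}(C\alpha u-c_*z)\,\omega\,dy\le(C\alpha-c_*\delta)\,m,
\]
where the last step uses \eqref{MP-con}. Together with \eqref{MP-2} this gives $c_*\delta\le C\alpha$, which is false for small $\alpha$. Theorem \ref{MP} is proved.
\end{proof}

\begin{rem}
The use of a bump function together with \eqref{half} is adapted from the proof of the boundary Harnack principle in arbitrary open sets by Ros-Oton and Serra \cite{RS2}.
\end{rem}

\subsection{Energy estimates near a rough boundary}\label{ext}
Let $0<s\le1$, assume \eqref{KPP}, and let $u$ solve \eqref{PDE} with $-\I=(-\Delta)^s$. The following notation covers all these values of $s$ at once.

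If $s=1$, put $X:=\Omega$, $d\mu:=dx$ and $U:=u$. If $s<1$, put $X:=\R^n\times(0,\infty)$ and identify $\Omega$ with $\Omega\times\{0\}$. In that case let
\[
U(\cdot,y):=P_y*u,\qquad P_y(x):=c_{n,s}\,y^{2s}(|x|^2+y^2)^{-\frac{n+2s}2},\qquad d\mu:=d_s\,y^{1-2s}\,dx\,dy,
\]
so that $U$ is the Caffarelli--Silvestre extension \cite{CS1}. In integrals over $X$, balls are taken in the ambient space of $X$.

In both cases $U$ is continuous on $\overline X$, positive on $X\cup\Omega$ and zero on the rest of $\overline X$. Moreover, $\nabla U\in L^2(\mu)$ on compact subsets of $X\cup\Omega$. With the usual choice of $d_s$,
\begin{equation}\label{weak}
\int_X\nabla U\cdot\nabla\xi\,d\mu=\int_\Omega f(u)\,\xi\,dx
\end{equation}
for all \emph{admissible} $\xi$, that is, for all continuous $\xi$ with compact support in $X\cup\Omega$ and $\nabla\xi\in L^2(\mu)$.

\begin{lem}\label{cut}
We have $\int_{X\cap B_R}|\nabla U|^2d\mu\le CR^n$ for $R\ge1$. The functions
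\[
\varrho_\delta:=\min\{1,(U/\delta-1)_+\}
\]
are supported in $X\cup\Omega$ and increase to $1$ there as $\delta\downarrow0$. For every $R$,
\begin{equation}\label{cut-1}
\lim_{\delta\to0}\int_{X\cap B_R}U^2|\nabla\varrho_\delta|^2\,d\mu=0.
\end{equation}
If $s=1$, then $u\in H^1_{loc}(\R^n)$.
\end{lem}
\begin{proof}
Let $\eta$ be a standard cut-off function between $B_R$ and $B_{2R}$. The function $\eta^2(U-\delta)_+$ is admissible, and \eqref{weak} gives
\[
\int_X\eta^2|\nabla(U-\delta)_+|^2d\mu\le C\int_XU^2|\nabla\eta|^2d\mu+CR^n\le CR^n.
\]
Letting $\delta\to0$ proves the first and the last assertion. The integral in \eqref{cut-1} is at most $4\int_{B_R\cap\{\delta<U<2\delta\}}|\nabla U|^2d\mu$, which tends to zero.
\end{proof}

\section{Monotonicity in arbitrary epigraphs}

\subsection{Nonlocal operators}

\begin{thm}\label{mono-nl}
Let $0<s<1$, let $\I$ be given by \eqref{Def}, and assume \eqref{KPP}. Let $u$ be a solution of \eqref{PDE} in an open set $\Omega$, and let $h\in\R^n$ satisfy $\Omega+h\subset\Omega$. Then
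\[
u(x+h)\ge u(x),\qquad\forall\,x\in\R^n.
\]
If $\Omega$ is an epigraph, then $u$ is strictly increasing in $x_n$ in $\Omega$.
\end{thm}
\begin{proof}
The function $v:=u(\cdot+h)$ is positive in $\Omega$ and solves the equation there. We verify \eqref{MP-con}. Let $\kappa\in[0,1)$ be such that $v\ge\kappa u$. For $R\ge1$, the weight $\omega_R:=\omega(\cdot/R)$ satisfies
\[
\omega\le\omega_R\le R^{n+2s}\omega,\qquad\omega_R(\cdot+h)\ge(1+|h|/R)^{-n-2s}\omega_R.
\]
Choose $R$ so large that $(1+|h|/R)^{-n-2s}\ge\frac{1+\kappa}2$. Since $v-\kappa u\ge0$,
\[
R^{n+2s}\,\omega*(v-\kappa u)\ge\omega_R*v-\kappa\,\omega_R*u\ge\frac{1-\kappa}2\,\omega_R*u\ge\frac{1-\kappa}2\,\omega*u.
\]
Theorem \ref{MP} now gives $v\ge u$.

Let $\Omega=E$ and $h=\tau e_n$ with $\tau>0$. Then $v>0=u$ on $\partial E$, so $v\not\equiv u$. If $v(x)=u(x)$ at some $x\in E$, then $0=\I u(x)-\I v(x)\le\M(u-v)(x)<0$, which is absurd.
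\end{proof}

\begin{rem}
Theorem \ref{mono-nl} applies to $\mathrm F_s$ and $\mathrm D_s$ with no condition on the eigenvectors of the matrices. Using both $h$ and $-h$, we see that solutions in half-spaces are one-dimensional, solutions in cylinders are constant along the axis, and solutions in periodic sets are periodic. The quotient of a positive solution and its translate is a classical tool for linear periodic operators; see \cite{LP}.
\end{rem}

Theorem \ref{MP} also gives uniqueness when there are no deep wells.

\begin{cor}\label{uc}
Let $\I=\mathrm F_s$ and $f(u)=u-u^p$ with $p>1$. If $\varphi$ is uniformly continuous, then \eqref{PDE} has at most one solution in $E$.
\end{cor}
\begin{proof}
By \cite[Theorem 4.11]{DQ}, any two solutions $u,v$ tend to $1$ as $\operatorname{dist}(x,\partial E)\to\infty$ in $E$. Let $v\ge\kappa u$ with $0\le\kappa<1$. By uniform continuity there is $t>0$ such that $v-\kappa u\ge\frac{1-\kappa}2$ in $B_1(x+te_n)$ for all $x\in E$. Since $\omega*u$ is bounded, \eqref{MP-con} follows. Hence $v\ge u$, and by symmetry $v=u$.
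\end{proof}

\subsection{The Laplacian}
The constants above degenerate as $s\to1$, so a different argument is needed. As in \cite{BCN2}, we write an equation in divergence form for a quotient. The main point is that the weight $u^2$ satisfies a Hardy inequality on the set where monotonicity fails by a definite amount.

\begin{thm}\label{mono-loc}
Let $\I=\Delta$ and assume \eqref{KPP}. Every solution of \eqref{PDE} in an epigraph $E$ is strictly increasing in $x_n$ in $E$.
\end{thm}
\begin{proof}
Fix $\eps>0$ and set
\[
\xi:=\Big(-\frac{\partial_nu}{u}-\eps\Big)_+,\qquad w:=u\xi=(-\partial_nu-\eps u)_+\qquad\text{in }E.
\]
Let $\eta\ge0$ be a Lipschitz function with compact support in $\R^n$.

\medskip
\emph{Step 1.} We show that
\begin{equation}\label{L-1}
\int_Eu^2|\nabla(\xi\eta)|^2dx\le\int_Ew^2|\nabla\eta|^2dx.
\end{equation}
For $\tau>0$ let $u_\tau:=u(\cdot+\tau e_n)$ and $\xi_\tau:=\big(\frac{u-u_\tau}{\tau u}-\eps\big)_+$. Where $\xi_\tau>0$ we have $u_\tau<u$, and so, by \eqref{KPP},
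\[
\operatorname{div}(u^2\nabla\xi_\tau)=\tau^{-1}\big(uf(u_\tau)-u_\tau f(u)\big)\ge0.
\]
Multiplying by $\xi_\tau\eta^2\varrho_\delta^2$ and integrating by parts, we obtain
\[
\int_Eu^2|\nabla(\xi_\tau\eta\varrho_\delta)|^2dx\le\int_Eu^2\xi_\tau^2|\nabla(\eta\varrho_\delta)|^2dx.
\]
Since $\xi_\tau\le1/\tau$, \eqref{cut-1} allows us to let $\delta\to0$, which removes $\varrho_\delta$. As $\tau\to0$, we have $\xi_\tau\to\xi$ locally uniformly in $E$. Also $u\xi_\tau\to w$ in $L^2(E\cap B_R)$ for each $R$, because $u\in H^1_{loc}(\R^n)$. Now \eqref{L-1} follows by lower semicontinuity.

\medskip
\emph{Step 2.} Let $z$ be Lipschitz with compact support in $E$, and suppose that $z=0$ wherever $\xi=0$. Then $-\partial_nu\ge\eps u$ on $\{z\ne0\}$, whence
\[
\eps\int_Eu^2z^2dx\le-\int_Eu\,\partial_nu\,z^2dx=\int_Eu^2z\,\partial_nz\,dx\le\|uz\|_{L^2}\|u\nabla z\|_{L^2}.
\]
Take $z=\varrho_\delta\min\{\xi\eta,M\}$. Let $\delta\to0$, using \eqref{cut-1}, and then let $M\to\infty$. With \eqref{L-1} this gives
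\begin{equation}\label{L-2}
\eps^2\int_Ew^2\eta^2dx\le\int_Ew^2|\nabla\eta|^2dx.
\end{equation}

\medskip
\emph{Step 3.} By Lemma \ref{cut}, $A:=\int_Ew^2e^{-\eps|x|}dx$ is finite. Choosing $\eta=(e^{-\eps|x|/2}-t)_+$ in \eqref{L-2} and letting $t\downarrow0$, we find $A\le A/4$. Thus $w\equiv0$. Since $\eps$ is arbitrary, $\partial_nu\ge0$ in $E$.

Finally, $u_\tau-u\ge0$ solves a linear equation with bounded coefficients in the connected set $E$, and it is positive on $\partial E$. The strong maximum principle gives $u_\tau>u$ in $E$. Theorem \ref{mono-loc} is proved.
\end{proof}

\begin{rem}
Besides $u-u^p$ with $p>1$, condition \eqref{KPP} is satisfied by every locally Lipschitz concave function vanishing at $0$.
\end{rem}

\section{Uniqueness up to the critical dimensions}

From now on $0<s\le1$, $p>1$ and $f(u)=u-u^p$. Solutions of \eqref{model} are smooth in $\Omega$.

\subsection{Arbitrary open sets}
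Let $u,v$ be two solutions of \eqref{model}, and let $U,V$ be as in Subsection \ref{ext}. Put
\[
\sigma:=\frac VU-1,\qquad w:=(v-u)_+,\qquad g(t):=(1+t)^p-(1+t),\qquad G(t):=\int_0^tg.
\]
On $[0,\infty)$ the function $G$ is convex, and both $G(t)$ and $tg(t)$ are comparable to $t^2+t^{p+1}$. Test the equation for $V$ with $U\xi$, test the equation for $U$ with $V\xi$, and subtract. For all admissible $\xi$ we get
\begin{equation}\label{sigma}
\int_XU^2\nabla\sigma\cdot\nabla\xi\,d\mu+\int_\Omega u^{p+1}g(\sigma)\,\xi\,dx=0.
\end{equation}
Define
\begin{gather*}
J(R):=\int_{X\cap B_R}U^2|\nabla\sigma_+|^2d\mu+\int_{\Omega\cap B_R}\big(u^{p-1}w^2+w^{p+1}\big)dx,\\
Y(R):=R^{-2s}\int_{\R^n}w^2\,\omega(x/R)\,dx,\qquad a(R):=\sup_{r\ge R}\Big(r^{-n}\int_{B_r}w^{p+1}dx\Big)^{\frac1{p+1}}.
\end{gather*}
The next lemma is a localized form of the classical argument in \cite{BO}.

\begin{lem}\label{energy}
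For $R\ge1$ we have $J(R)\le CY(R)\le CR^{n-2s}a(R)^2\le CR^{n-N}$.
\end{lem}
\begin{proof}
Let $\eta$ be Lipschitz with bounded support, and let $\varrho_\delta$ be the cut-off functions associated with $V$. Take $\xi=\sigma_+\eta^2\varrho_\delta^2$ in \eqref{sigma} and use Young's inequality. Since $U\sigma_+=(V-U)_+\le V$, \eqref{cut-1} allows us to let $\delta\to0$, and we obtain
\begin{equation}\label{cacc}
\frac12\int_XU^2|\nabla\sigma_+|^2\eta^2d\mu+\int_\Omega u^{p+1}g(\sigma)\sigma_+\eta^2dx\le2\int_X(V-U)_+^2|\nabla\eta|^2d\mu.
\end{equation}
Let $\eta$ be a standard cut-off function between $B_R$ and $B_{2R}$. If $s=1$, the right-hand side is clearly at most $CY(R)$. The same holds for $s<1$, because $(V-U)_+^2\le P_y*w^2$ and $P_y*\mathbf 1_{B_{2R}}\le C\omega(\cdot/R)$ for $y\le2R$. This proves the first inequality.

The second follows from H\"older's inequality on the balls $B_{2^jR}$, $j\ge0$. Applying these two inequalities at all radii $r\ge R$ gives $a(R)^{p+1}\le CR^{-2s}a(R)^2$. As $w$ is bounded, $a(R)$ is finite. Hence $a(R)\le CR^{-\frac{2s}{p-1}}$, which gives the third inequality.
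\end{proof}

\begin{thm}\label{uniq-open}
If $n\le N$, then \eqref{model} has at most one solution in any open set $\Omega\subset\R^n$.
\end{thm}
\begin{proof}
If $n<N$, Lemma \ref{energy} gives $w\equiv0$ at once. If $n=N$, it gives $w\in L^{p+1}(\R^n)$. By H\"older's inequality, for every $\rho>0$,
\[
Y(R)\le CR^{-2s}\rho^n+C\|w\|^2_{L^{p+1}(\R^n\setminus B_\rho)}.
\]
So $Y(R)\to0$ as $R\to\infty$, and again $w\equiv0$. Thus $v\le u$, and the roles of $u$ and $v$ can be exchanged.
\end{proof}

\subsection{Arbitrary epigraphs}
We first record two standard facts. For a ball $B$, let $\lambda_B$ be the first Dirichlet eigenvalue of $(-\Delta)^s$ in $B$. Let $\phi_B$ be the positive eigenfunction, extended by zero, with maximum $1$; this maximum is attained at the center. If $\lambda_B<1$, then $\eps\phi_B$ is a subsolution for small $\eps>0$.

\begin{lem}\label{asym}
Every solution of \eqref{model} satisfies $u\le1$. If $\overline B\subset\Omega$, then $u^{p-1}\ge1-\lambda_B$ at the center of $B$.
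\end{lem}
\begin{proof}
Take $x_0$ with $u(x_0)>\sup u-\eps$, and a fixed bump function $0\le b\le1$ with $b(0)=1$. At a maximum point of $u+\eps b(\cdot-x_0)$ we have $u>\sup u-\eps$ and $f(u)\ge-C\eps$. Hence $f(\sup u)\ge0$, that is, $u\le1$.

Next, let $t$ be the largest number with $t\phi_B\le u$. At a contact point $y\in B$ we have $f(u(y))\le\lambda_Bu(y)$. Therefore $t^{p-1}\ge u(y)^{p-1}\ge1-\lambda_B$, and $u\ge t$ at the center.
\end{proof}

\begin{lem}\label{subsuper}
Let $\Omega$ be open, and connected if $s=1$. Let $0\le\underline u\le\overline u\le1$ be continuous in $\R^n$, and suppose that they are respectively a viscosity subsolution and supersolution of $(-\Delta)^su=f(u)$ in $\Omega$, with $\emptyset\ne\operatorname{supp}\underline u\subset\Omega$. Assume that $\partial\Omega$ is smooth, or that $\overline u=0$ outside $\Omega$. Then \eqref{model} has a solution with $\underline u\le u\le\overline u$.
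\end{lem}
\begin{proof}
Exhaust $\Omega$ by smooth open sets $\Omega_j\Subset\Omega$. Since $f(t)+pt$ increases on $[0,1]$, monotone iteration yields solutions in $\Omega_j$ which lie between $\underline u$ and $\overline u$ and equal $\underline u$ outside $\Omega_j$. By interior estimates, a subsequence converges to a function $u$ which solves the equation in $\Omega$ and vanishes outside. It is positive in $\Omega$ by the strong maximum principle. Continuity at $\partial\Omega$ follows from the usual exterior ball barrier in the first case, and from $0\le u\le\overline u$ in the second.
\end{proof}

In an epigraph, monotonicity gains one dimension. The weights in \eqref{sigma} increase with $x_n$, and this leads to a Rellich type inequality, in the spirit of the identity used in \cite{EL}.

\begin{thm}\label{uniq-epi}
If $n\le N+1$, then \eqref{model} has at most one solution in any epigraph $E\subset\R^n$.
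\end{thm}
\begin{proof}
The minimum of two solutions is a supersolution, and $E$ contains arbitrarily large balls. By Lemma \ref{subsuper}, some solution lies below any two given ones. It is therefore enough to consider solutions $u\le v$, so that $\sigma\ge0$. By Theorems \ref{mono-nl} and \ref{mono-loc}, the functions $u$, $v$ and $U$ are nondecreasing in $x_n$. Put
\[
Q:=\partial_n(u^{p+1})\,G(\sigma)\ge0\qquad\text{in }E.
\]

\medskip
\emph{Step 1.} We claim that, for $R\ge1$,
\begin{equation}\label{rellich}
\int_{E\cap B_{R/2}}Q\,dx\le\frac CR\,J(2R).
\end{equation}
Consider the convex functional
\[
\mathcal E(\zeta):=\frac12\int_{X\cap B_{2R}}U^2|\nabla\zeta|^2d\mu+\int_{E\cap B_{2R}}u^{p+1}G(\zeta)\,dx,\qquad\zeta\ge0.
\]
We have $\mathcal E(\sigma)\le CJ(2R)<\infty$. Take $\psi\in C_c^\infty(B_2)$ with $0\le\psi\le1$ and $\psi=1$ in $B_1$. For small $\tau>0$, the map
\[
\Phi(z):=z+\tau\psi(z/R)\,e_n
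\]
is a diffeomorphism of $B_{2R}$ and is the identity outside. It only changes the coordinate $x_n$, maps $X\cup E$ into itself, and satisfies $|D\Phi-I|\le C\tau/R$. Moreover $U\circ\Phi^{-1}\le U$, and $\Phi^{-1}(x)=x-\tau e_n$ in $B_{R/2}$. A change of variables gives
\begin{equation}\label{compet}
\mathcal E(\sigma\circ\Phi)\le\Big(1+\frac{C\tau}R\Big)\Big(\mathcal E(\sigma)-\int_{E\cap B_{R/2}}\big[u(x)^{p+1}-u(x-\tau e_n)^{p+1}\big]G(\sigma)\,dx\Big).
\end{equation}

We check that \eqref{sigma} holds for $\xi:=\sigma\circ\Phi-\sigma$. This function has bounded support and $U\nabla\xi\in L^2(\mu)$. In addition $u|\xi|\le1$ and $u^pg(\sigma)\le1$ in $E$. Insert the admissible function $\varrho_\delta\max\{-M,\min\{\xi,M\}\}$ in \eqref{sigma}. The term containing $\nabla\varrho_\delta$ tends to zero with $\delta$, by \eqref{cut-1} and the Cauchy--Schwarz inequality. We then let $M\to\infty$ by dominated convergence.

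By convexity it follows that $\mathcal E(\sigma)\le\mathcal E(\sigma\circ\Phi)$. So the integral in \eqref{compet} is at most $C\tau R^{-1}\mathcal E(\sigma)$. Dividing by $\tau$ and using Fatou's lemma, we obtain \eqref{rellich}.

\medskip
\emph{Step 2.} For $0<\eps<1$ let $w_\eps:=(v-(1+\eps)u)_+$. By Lemma \ref{asym} and the continuity of $\varphi$, the support of $w_\eps$ meets each cylinder $\{|x'|\le\rho\}$ in a bounded set. Where $w_\eps>0$ we have $\sigma>\eps$, so $w_\eps^p\le u^p\sigma^p\le C\eps^{-1}u^pG(\sigma)$. Since $\partial_nv\ge0$,
\[
-\partial_n(w_\eps^{p+1})\le2(p+1)\,w_\eps^p\,\partial_nu\le C\eps^{-1}Q.
\]
Integrating from $x_n$ to $+\infty$, we find
\begin{equation}\label{line}
w_\eps(x)^{p+1}\le\frac C\eps\int_{\varphi(x')}^\infty Q(x',t)\,dt.
\end{equation}
Thus $Q\equiv0$ implies $v=u$. If $n<N+1$, then $Q\equiv0$ by \eqref{rellich} and Lemma \ref{energy}, and the proof is complete.

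\medskip
\emph{Step 3.} Let $n=N+1$. Then $J(R)\le CR$, and $Q\in L^1(E)$ by \eqref{rellich}. For every $\rho$, \eqref{line} and the support property in Step 2 give
\[
\limsup_{R\to\infty}\frac1R\int_{B_R}w_\eps^{p+1}dx\le\frac C\eps\int_{E\cap\{|x'|>\rho\}}Q\,dx.
\]
Hence the left-hand side is zero. Distinguishing the cases $\sigma\le2\eps$ and $\sigma>2\eps$, we also have
\[
w^{p+1}\le(2\eps)^{p-1}u^{p-1}w^2+(2w_\eps)^{p+1}.
\]
Therefore $\limsup_{R\to\infty}R^{-1}\int_{B_R}w^{p+1}dx\le C\eps^{p-1}$, with $C$ independent of $\eps$. So $\int_{B_R}w^{p+1}dx=o(R)$, which means that $a(R)=o(R^{-\frac{2s}{p-1}})$. Lemma \ref{energy} now gives $J(R)=o(R)$, and \eqref{rellich} gives $Q\equiv0$. Theorem \ref{uniq-epi} is proved.
\end{proof}

\section{Non-uniqueness above the critical dimensions}

We start from a periodic set in $\R^d$ whose principal eigenvalue is exactly $f'(0)=1$, and enlarge it by an amount proportional to $|x|^{-2s}$. At large scales the enlargement acts as a Hardy potential. This leads to two different decay rates for solutions, as it does for the equation $-\Delta a-c|x|^{-2}a+a^p=0$ (see \cite{Ci}). The correctors used below are those of periodic homogenization in perforated domains; compare \cite{V}.

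Write $\LL:=(-\Delta)^s-1$. Recall that, for $d>2s$,
\begin{equation}\label{mu}
(-\Delta)^s|x|^{-\gamma}=\nu(\gamma)|x|^{-\gamma-2s}\quad\text{in }\R^d\setminus\{0\},\qquad0<\gamma\le\frac{d-2s}2,
\end{equation}
where $\nu$ is positive and strictly increasing on this interval. For $s=1$ we have $\nu(\gamma)=\gamma(d-2-\gamma)$; for $s<1$ see \cite[Section 3]{FLS}.

\subsection{Barriers in almost periodic sets}

\begin{lem}\label{barrier}
Let $d>2s$ and $0<\gamma_1<\gamma_2<\gamma_3\le\frac{d-2s}2$. There exist a smooth open set $D\subset\R^d$, a radius $R_0$, and bounded continuous functions $w_1,w_2,w_3$ on $\R^d$, smooth in $D_*:=D\setminus\overline{B_{R_0}}$, such that:
\begin{itemize}
\item[(i)] $\LL w_1\le-c|x|^{-\gamma_1-2s}$, and $\LL w_i\ge c|x|^{-\gamma_i-2s}$ for $i=2,3$, in $D_*$;
\item[(ii)] $w_1\le0$ outside $D$, and $w_2,w_3>0$ in $\R^d$;
\item[(iii)] $|w_i|\le C|x|^{-\gamma_i}$ in $D_*$; moreover, $\limsup|x|^{\gamma_1}w_1>0$ and $w_3/w_2\to0$ as $|x|\to\infty$ in $D$;
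\item[(iv)] $D$ contains a closed ball $\overline B$ with $\lambda_B<1$. If $s=1$, then $D$ is connected and uniformly smooth.
\end{itemize}
\end{lem}
\begin{proof}
\emph{Step 1. Reduction to an expansion.} In Steps 2 and 3 we find $\lambda,q,\kappa>0$, depending only on $d$ and $s$, with the following property. For each $\beta>0$ and all large $k_0$ there is a smooth open set $D\supset B_{k_0/2}$, and for each $\gamma\in\{\gamma_1,\gamma_2,\gamma_3\}$ there is a function $z_\gamma$, such that, as $|x|\to\infty$,
\begin{gather}
\big((-\Delta)^s-\lambda\big)z_\gamma=\big(q\nu(\gamma)-\kappa\beta+o(1)\big)|x|^{-\gamma-2s}\qquad\text{in }D,\label{exp}\\
c\,d_D^s-o(|x|^{-2s})\le|x|^\gamma z_\gamma\le C\,d_D^s+o(|x|^{-2s})\qquad\text{in }\overline D.\label{size}
\end{gather}
Here $d_D:=\operatorname{dist}(\cdot,\R^d\setminus D)$ is bounded and does not tend to zero at infinity. For $s<1$, the function $z_\gamma$ is bounded, continuous and nonnegative in $\R^d$, and vanishes outside $D$.

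Granting this, choose $\beta$ with $q\nu(\gamma_1)<\kappa\beta<q\nu(\gamma_2)$. With $\langle x\rangle:=(1+|x|^2)^{1/2}$, set
\[
w_1:=z_{\gamma_1}-\eps\langle x\rangle^{-\gamma_1-2s},\qquad w_i:=z_{\gamma_i}+\eps\langle x\rangle^{-\gamma_i-2s}\quad(i=2,3).
\]
Since $\gamma<d$, we have $|(-\Delta)^s\langle x\rangle^{-\gamma-2s}|\le C\langle x\rangle^{-\gamma-2s}$. For small $\eps>0$ and large $R_0$, \eqref{exp} therefore gives (i) with $(-\Delta)^s-\lambda$ in place of $\LL$.

By \eqref{size}, outside $B_{R_0}$ we have $w_1<0$ on $\partial D$, and $w_i$ is comparable to $|x|^{-\gamma_i}(d_D^s+|x|^{-2s})$ in $\overline D$ for $i=2,3$. This and \eqref{size} give (iii). Property (ii) is clear for $s<1$. For $s=1$ we keep the $w_i$ on $\overline D\setminus B_{R_0}$ and extend them to bounded continuous functions with the signs required in (ii). Finally, a dilation by the factor $\lambda^{\frac1{2s}}$ replaces $\lambda$ by $1$, and the ball in (iv) exists when $k_0$ is large.

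\medskip
\emph{Step 2. The case $s=1$.} Here $d\ge3$. Let $\Lambda:=4\mathbb Z^d$ and
\[
D_0:=\R^d\setminus\bigcup_{k\in\Lambda}\overline{B_1(k)},\qquad D:=\R^d\setminus\bigcup_{k\in\Lambda,\ |k|\ge k_0}\overline{B_{1-\beta|k|^{-2}}(k)}.
\]
Let $\lambda>0$ and $\phi>0$ be the principal periodic Dirichlet eigenvalue and eigenfunction of $-\Delta$ in $D_0$, and put $\LL_0:=-\Delta-\lambda$. By Hopf's lemma, $\nabla\phi\ne0$ on $\partial D_0$. Integrals in this step are taken over one period cell. By the Fredholm alternative, there are periodic functions, smooth in $\overline{D_0}$, such that
\begin{align*}
\LL_0\chi_i&=2\partial_i\phi,&\chi_i|_{\partial D_0}&=0,\\
\LL_0\chi_{ij}&=\delta_{ij}\phi+\partial_i\chi_j+\partial_j\chi_i-q_{ij},&\chi_{ij}|_{\partial D_0}&=0,\\
\LL_0\zeta&=-\kappa,&\zeta|_{\partial D_0}&=|\nabla\phi|.
\end{align*}
The first problem is solvable because $\int_{D_0}\phi\,\partial_i\phi=0$. The other two are solvable for the constants determined by
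\[
q_{ij}\int_{D_0}\phi=\int_{D_0}\phi\,(\delta_{ij}\phi+\partial_i\chi_j+\partial_j\chi_i),\qquad\kappa\int_{D_0}\phi=\int_{\partial D_0}|\nabla\phi|^2>0.
\]
The symmetries of the cube give $q_{ij}=q\delta_{ij}$. To see that $q>0$, note that $h:=\chi_1/\phi$ is periodic, is smooth up to the boundary, and satisfies $\operatorname{div}(\phi^2(e_1+\nabla h))=0$. Integration by parts gives
\[
q\int_{D_0}\phi=\int_{D_0}\phi^2(1+\partial_1h)=\int_{D_0}\phi^2|e_1+\nabla h|^2.
\]
This is positive, since $x_1+h$ is not constant in the connected set $D_0$.

Extend $\phi,\chi_i,\chi_{ij},\zeta$ to smooth periodic functions on $\R^d$. The errors in their equations vanish to infinite order on $\partial D_0$, so they are $O(|x|^{-3})$ in $D$. With $a:=|x|^{-\gamma}$, define
\[
z_\gamma:=a\phi+\sum_i\partial_ia\,\chi_i+\sum_{i,j}\partial_{ij}a\,\chi_{ij}+\beta|x|^{-\gamma-2}\zeta.
\]
When $\LL_0$ is applied, the terms containing first derivatives of $a$ cancel, and we are left with
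\[
\LL_0z_\gamma=-q\Delta a-\kappa\beta|x|^{-\gamma-2}+O(|x|^{-\gamma-3})\qquad\text{in }D.
\]
This is \eqref{exp}. On $\partial D$ we have $\phi=-\beta|x|^{-2}\zeta+O(|x|^{-3})$ and $\chi_i,\chi_{ij}=O(|x|^{-2})$. Hence $|x|^\gamma z_\gamma=O(|x|^{-3})$ on $\partial D$. Moreover, $|x|^\gamma z_\gamma-\phi$ and its gradient are $O(|x|^{-1})$. Since $\phi>0$ in $D_0$ and $\nabla\phi\ne0$ on $\partial D_0$, \eqref{size} follows.

\medskip
\emph{Step 3. The case $s<1$.} Write $H:=(-\Delta)^s$, and let $K(y)=C_{d,s}|y|^{-d-2s}$ be its kernel. With the same lattice $\Lambda$, we now take a union of balls:
\[
D:=B_{k_0/2}\cup\bigcup_{k\in\Lambda,\ |k|\ge k_0}B_{r_k}(k),\qquad r_k:=1+\beta|k|^{-2s}\le\frac32.
\]
Sums over $j$ run over $\Lambda\setminus\{0\}$. For functions $\xi$ vanishing outside $B_1$, let
\[
T\xi(y):=\sum_j\int_{B_1}K(y-z-j)\,\xi(z)\,dz,\qquad y\in B_1.
\]
Thus $(H-T)\xi$ is the fractional Laplacian of the periodic extension of $\xi$. The operator $T$ has a smooth, positive, symmetric kernel. So $H-T$, with Dirichlet conditions in $B_1$, has compact resolvent and a simple lowest eigenvalue $\lambda>0$, with a positive even eigenfunction $\phi$. Put $\LL_0:=H-T-\lambda$.

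By the regularity theory for the Dirichlet problem \cite{RS1} and comparison with $(1-|y|^2)_+^s$, the function $\phi$ is comparable to $(1-|y|^2)_+^s$. For the same reasons, if $F$ is bounded, smooth in $B_1$ and orthogonal to $\phi$, then $\LL_0\chi=F$ has a continuous solution which is smooth in $B_1$ and satisfies $|\chi|\le C\phi$ and $|H\chi|\le C$ there.

Let $m:=\int\phi$ and $S:=K*\phi$. For $y\in\overline{B_1}$ we have $S(y-j)=mK(j)+O(|j|^{-d-2s-1})$. So the series in
\[
b(y):=\sum_jj\,\big(S(y-j)-mK(j)\big),\qquad h(y):=2s\lambda\phi(y)+\sum_j\int_{B_1}j\cdot\nabla K(y-z-j)\,\phi(z)\,dz
\]
converge absolutely. The vector field $b$ is odd, hence orthogonal to $\phi$. The function $h$ is positive, since $j\cdot(j-y+z)>0$. We put
\[
q:=4^{-d}m,\qquad\kappa:=\frac1m\int_{B_1}h\phi>0,
\]
and solve $\LL_0\chi=b$ componentwise and $\LL_0\zeta=h-\kappa$. With $a:=|x|^{-\gamma}$ and $\epsilon_k:=|k|^{-\gamma-2s}$, define for $|k|\ge k_0$
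\[
\xi_k:=a(k)\phi+\nabla a(k)\cdot\chi+\beta\epsilon_k\zeta,\qquad z_\gamma(x):=\sum_{|k|\ge k_0}\xi_k\Big(\frac{x-k}{r_k}\Big).
\]
For $|k|<k_0$ let $\xi_k:=0$ and $r_k:=1$; in the sums below, the coefficients $a$, $\nabla a$ and $\epsilon$ are read as zero at these lattice points. If $k_0$ is large, then $\xi_k$ is comparable to $a(k)\phi$ for $|k|\ge k_0$, which gives \eqref{size}.

At $x=k+r_ky$, with $y\in B_1$, we have
\begin{equation}\label{sum}
Hz_\gamma(x)=r_k^{-2s}H\xi_k(y)-\sum_j\int_{B_1}r_{k+j}^dK(r_ky-r_{k+j}z-j)\,\xi_{k+j}(z)\,dz.
\end{equation}
We expand this as $|k|\to\infty$, uniformly in $y$. Since $\gamma<d$, any sequence $c_i=o(|i|^{-\gamma})$ on $\Lambda$ satisfies
\begin{equation}\label{tail}
\sum_{|j|>|k|/2}\big(|c_{k+j}|+|c_k|\big)|j|^{-d-2s}=o(\epsilon_k),
\end{equation}
and the same holds with $O$ in place of $o$.

The kernel in \eqref{sum} differs from $K(y-z-j)$ by at most $C(r_k+r_{k+j}-2)|j|^{-d-2s}$. For fixed $j$, the difference divided by $\beta|k|^{-2s}$ converges to
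\[
\frac{d}{dr}\Big|_{r=1}r^{-2s}K(y-z-j/r)=-2sK(y-z-j)+j\cdot\nabla K(y-z-j).
\]
We use dominated convergence for $|j|\le|k|/2$ and \eqref{tail} for the other terms. Also, $r_k^{-2s}H\xi_k=H\xi_k-2s\beta\epsilon_kH\phi+o(\epsilon_k)$ and $H\phi-T\phi=\lambda\phi$. Altogether,
\begin{equation}\label{sum2}
(H-\lambda)z_\gamma(x)=\LL_0\xi_k(y)-\beta\epsilon_kh(y)-\sum_j\int_{B_1}K(y-z-j)(\xi_{k+j}-\xi_k)(z)\,dz+o(\epsilon_k).
\end{equation}

In the last sum, the terms containing $\chi$ and $\zeta$ contribute $o(\epsilon_k)$. For $|j|>|k|/2$ this is \eqref{tail}. For $|j|\le|k|/2$ their contribution is at most
\[
C\big(|k|^{-\gamma-1}+\epsilon_k\big)\sum_{|j|\le|k|/2}\frac{|j|^{1-d-2s}}{|k|}\le C\big(|k|^{-\gamma-1}+\epsilon_k\big)|k|^{-\min\{1,2s\}}\log|k|=o(\epsilon_k).
\]
The terms containing $\phi$ give $\sum_j(a(k+j)-a(k))S(y-j)$, which we write as
\[
\nabla a(k)\cdot\sum_{|j|\le|k|/2}j\,S(y-j)+\sum_j\big(a(k+j)-a(k)-\mathbf 1_{\{|j|\le|k|/2\}}\nabla a(k)\cdot j\big)S(y-j).
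\]
Since $K$ is even, the first part equals $\nabla a(k)\cdot b(y)+O(\epsilon_k/|k|)$. In the second part put $j=|k|\vartheta$ and $\hat k=k/|k|$. For small $\delta$, the ranges $|\vartheta|<\delta$, $|\vartheta+\hat k|<\delta$ and $|\vartheta|>1/\delta$ contribute at most $C(\delta^{2-2s}+\delta^{d-\gamma}+\delta^{2s})\epsilon_k$. On the remaining range $S(y-j)=(m+o(1))K(j)$, and we have a Riemann sum. By \eqref{mu}, the second part is therefore
\[
q\epsilon_k\,P.V.\int_{\R^d}\big(a(\hat k+\vartheta)-a(\hat k)\big)K(\vartheta)\,d\vartheta+o(\epsilon_k)=-q\nu(\gamma)\epsilon_k+o(\epsilon_k).
\]
Since $\LL_0\xi_k=\nabla a(k)\cdot b+\beta\epsilon_k(h-\kappa)$, formula \eqref{sum2} becomes \eqref{exp}. Lemma \ref{barrier} is proved.
\end{proof}

The inequality $d>N$ is equivalent to $\frac{2s}{p-1}<\frac{d-2s}2$. Whenever it holds, we apply Lemma \ref{barrier} with
\begin{equation}\label{gam}
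\gamma_1:=\frac{2s}{p-1}<\gamma_2<\gamma_3:=\frac{d-2s}2,\qquad\text{so that}\quad\gamma_1+2s=p\gamma_1.
\end{equation}
We also put $m_0:=\max\{1,\sup w_1\}$ and fix $M$ such that $Mw_2>m_0$ in $\overline{B_{R_0}}$.

\subsection{Open sets and the conjecture of Berestycki and Graham}

\begin{thm}\label{non-open}
If $n>N$, there is a smooth open set $D\subset\R^n$ in which \eqref{model} has two distinct solutions. For $s=1$, the set $D$ is connected and uniformly smooth.
\end{thm}
\begin{proof}
Take $d=n$ and set
\[
\underline u:=\eps(w_1-Mw_2)_+,\qquad\overline u:=\min\{1,Mw_2\}.
\]
The support of $\underline u$ lies in $D_*$. For small $\eps>0$ we have $\underline u\le1$. Where $\underline u>0$, Lemma \ref{barrier} and \eqref{gam} give, again for small $\eps$,
\begin{equation}\label{subsol}
\LL\big(\eps(w_1-Mw_2)\big)\le-c\eps|x|^{-p\gamma_1}\le-\underline u^p.
\end{equation}
So $\underline u$ is a subsolution. Every point of $D$ where $\overline u<1$ lies in $D_*$, and there $\LL w_2\ge0$. So $\overline u$ is a supersolution.

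Lemma \ref{subsuper} yields solutions $u_1,u_2$ with $\eps'\phi_B\le u_1\le\overline u$ and $\underline u\le u_2\le1$, where $\eps'>0$ is small. They are different, because $u_1=O(|x|^{-\gamma_2})$ while $\limsup_{|x|\to\infty}|x|^{\gamma_1}u_2>0$.
\end{proof}

\begin{cor}\label{BGcor}
Let $\I=\Delta$. Uniqueness for \eqref{PDE}, in all uniformly smooth domains of $\R^n$ and for all strong-KPP nonlinearities, holds if and only if $n\le2$.
\end{cor}
\begin{proof}
For $n\ge3$, apply Theorem \ref{non-open} with $s=1$ and $p>\frac{n+2}{n-2}$. For $n\le2$ and general $f$, the proof of \eqref{cacc} gives
\[
\int_\Omega\big(vf(u)-uf(v)\big)\sigma_+\eta^2dx\le2\int_\Omega w^2|\nabla\eta|^2dx.
\]
Since $w$ is bounded, logarithmic cut-off functions make the right-hand side tend to zero. As $vf(u)-uf(v)>0$ where $v>u$, we conclude that $v\le u$, and by symmetry $v=u$.
\end{proof}

\subsection{Epigraphs}
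We now carry the two decay rates from the cylinder $D\times\R$ over to an epigraph. The cylinder has to be closed far below and opened far above. Both changes are absorbed by one supersolution, which tends to infinity on every vertical line.

\begin{thm}\label{non-epi}
If $n>N+1$, there is $\varphi\in C^\infty(\R^{n-1})$ such that \eqref{model} has two distinct solutions in the epigraph of $\varphi$.
\end{thm}
\begin{proof}
Take $d=n-1$ and write $x=(x',t)$. On functions of $x'$ alone, the operators $\LL$ of $\R^n$ and of $\R^d$ agree.

\medskip
\emph{Step 1. The auxiliary supersolution.} Let $\psi:\R\to[0,1]$ be smooth, with $\psi=0$ on $[-1,1]$ and $\psi=1$ outside $[-2,2]$. For numbers $T_i\ge2^i$ to be chosen, put $\psi_i(t):=\psi(t/T_i)$. We claim that
\begin{equation}\label{comm}
\big|\LL(\psi_iw_3)-\psi_i\LL w_3\big|\le C_2T_i^{-2s}\qquad\text{in }D_*\times\R,
\end{equation}
with $C_2$ independent of $T_i$. This is clear for $s=1$. For $s<1$, the difference equals
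\[
\frac{C_{n,s}}2\int_{\R^n}w_3(x'+y')\,\frac{2\psi_i(t)-\psi_i(t+y_n)-\psi_i(t-y_n)}{|y|^{n+2s}}\,dy,
\]
and the numerator is bounded by $C\min\{1,|y|^2/T_i^2\}$, which proves the claim.

By Lemma \ref{barrier}, for each integer $j\ge0$ the set $Z_j:=\{x'\in D_*\mid w_2\le2^{j+1}w_3\}$ is bounded, and $\LL w_2\ge c_j>0$ on it. Choose the $T_i$ so large that $C_2\sum_{i>j}T_i^{-2s}\le c_j$ for all $j\ge0$. Define
\[
W_j:=\Big(j+\sum_{i>j}\psi_i(t)\Big)w_3(x')+(1+2^{-j})\,w_2(x'),\qquad W:=\min_{j\ge0}W_j.
\]
The sums and the minimum are locally finite, and each $W_j$ grows at most logarithmically. So $W$ is continuous, and
\begin{equation}\label{W}
W\ge w_2+w_3\sum_{i\ge1}\psi_i,\qquad W(x',0)\le2w_2(x').
\end{equation}
In particular, $W\to\infty$ as $|t|\to\infty$, locally uniformly in $x'\in\R^d$.

Let $x\in D_*\times\R$ and $W(x)=W_j(x)$. Then
\[
0\le W_{j+1}(x)-W_j(x)\le w_3(x')-2^{-j-1}w_2(x'),
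\]
so $x'\in Z_j$. By \eqref{comm} and the choice of the $T_i$, we get $\LL W_j(x)\ge0$. Thus, at each point of $D_*\times\R$, the function $W$ is touched from above, globally, by a function $W_j$ with $\LL W_j\ge0$ at that point.

\medskip
\emph{Step 2. The epigraph.} Choose a smooth function $\ell>0$ on $\R^d$ such that $MW>m_0$ whenever $|t|\ge\ell(x')$. The set $Z:=\{x'\mid w_1\ge Mw_2\}$ is closed and is contained in $D_*$. Hence there is a smooth function $\vartheta:\R^d\to[-1,1]$ with $\vartheta=-1$ on $Z$ and $\vartheta=1$ outside $D$. Let $E$ be the epigraph of $\varphi:=\vartheta\ell$, and set
\[
\underline u:=\eps(w_1-MW)_+,\qquad\overline u:=\min\{1,MW\}.
\]

The support of $\underline u$ is contained in $\{x'\in Z,\ |t|<\ell(x')\}\subset E$. At each point where it is positive, $\underline u$ is touched from below by a function $\eps(w_1-MW_j)$, which satisfies the analogue of \eqref{subsol} at that point. So $\underline u$ is a subsolution for small $\eps$.

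Let $x\in E$ with $\overline u(x)<1$. Then $t<\ell(x')$, which forces $x'\in D$. Also $Mw_2(x')<1$, so $x'\in D_*$. By Step 1, $\overline u$ is a supersolution in $E$.

Lemma \ref{subsuper} yields solutions $u_1\le\overline u$ and $u_2\ge\underline u$; for $u_1$ we use a subsolution $\eps'\phi_B$ in a large ball. By \eqref{W} and Lemma \ref{barrier}, as $|x'|\to\infty$ in $D$,
\[
u_1(x',0)=O(|x'|^{-\gamma_2}),\qquad\limsup|x'|^{\gamma_1}u_2(x',0)>0.
\]
Hence $u_1\ne u_2$, and Theorem \ref{non-epi} is proved.
\end{proof}

\begin{rem}
By Section 3, both solutions in Theorem \ref{non-epi} are strictly increasing in $x_n$. By Lemma \ref{asym}, both tend to $1$ as $\operatorname{dist}(x,\partial E)\to\infty$ in $E$. So these two properties together do not determine the solution in a general epigraph.
\end{rem}

\end{document}
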